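\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{T}{Theorem}[section]
\newtheorem{Cor}[T]{Corollary}
\newtheorem{TL}[T]{Lemma}
\newtheorem{Prop}[T]{Proposition}
\theoremstyle{definition}\newtheorem{D}[T]{Definition}
\theoremstyle{remark}\newtheorem{remark}[T]{Remark}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\calo}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Res}{\op{Res}}
\newcommand{\Fil}{\op{Fil}}
\newcommand{\tr}{\op{tr}}
\newcommand{\dv}{\op{div}}
\newcommand{\AJ}{\op{AJ}}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{The normalized $p$-adic Green function:\\ Noether's formula and heights of Gross--Schoen cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
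\tableofcontents

\section{Introduction}

This article answers a question left open by Besser in \cite{B05}, where he constructs a $p$-adic intersection theory on arithmetic surfaces. The Green function of that theory is only defined up to an additive constant. Besser proves adjunction and Riemann--Roch formulas, and notes that the undetermined constant kept him from a Noether formula. As far as we know it has remained undetermined since (cf. \cite{BBM}). We determine the constant, prove the Noether formula, and compute the $p$-adic height of the Gross--Schoen cycle in terms of the resulting invariants.

Over the complex numbers the constant is fixed by Arakelov's condition
$$\int_X G(P,\cdot)\,\mu=0,$$
and what is missing $p$-adically is the integral. The weight filtration on the fundamental group has a canonical splitting, so the homology of $X$ acts canonically on Coleman functions. This action replaces $\bar\partial$, and the integral is then forced by the residue theorem. It gives a canonical self-intersection of the dualizing sheaf, and $p$-adic analogues $\delta$ and $\varphi$ of the invariants of Faltings and Kawazumi--Zhang. Our main formula is
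$$\pair{\Delta_e,\Delta_e}=\frac{2g+1}{2g-2}\,(\omega\cdot\omega)_a-\sum_v\varphi_v ,$$
where $(2g-2)e$ is a canonical divisor and the left hand side is Nekov\'a\v r's height of the Gross--Schoen cycle on $X^3$.

We should say what is assumed. The prime $p$ is odd, as in \cite{Vo}. The normalization holds for any reduction type, and the Noether formula for any semistable model. The height formula needs good reduction above $p$. Each term of the Noether formula has a meaning once the Green function is normalized and a log function on the Hodge line is chosen, and the formula itself then follows quickly from the complex one. The height formula lies deeper. It also tests the normalization: shifting $G$ by a constant changes $(\omega\cdot\omega)_a$ and no other term.

We begin by constructing the integral and the normalized Green function (cf. Theorem \ref{thm:green}). The following section contains the Noether formula (Theorem \ref{thm:noether}). We then build a mixed extension out of the fundamental group and compute all its local heights, which gives the height formula (Theorem \ref{thm:height}). The last section identifies the terms away from $p$ with Zhang's graph invariant. Two appendices collect the results we use on fundamental groups and on heights.

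The real-valued height formula is due to Zhang \cite{Z10}, with a different proof. The complex invariant $\varphi$ was found by him and by Kawazumi \cite{Ka}, and its relation with biextensions appears in \cite{HR} and \cite{dJ}. The contractions of Section \ref{sec:mixed} go back to Morita \cite{Mo}. Heights of mixed extensions cut out of a fundamental group are the basis of quadratic Chabauty \cite{BaD}, and our treatment of monodromy follows Betts and Dogra \cite{BeD}. For logarithms of rational functions, our integral is close in spirit to the triple index of Besser and de Jeu \cite{BJ}.

\section{Integration of Coleman functions over a curve}\label{sec:int}

Let $K=\overline{\Q}_p$, with a fixed branch of the logarithm. Let $X$ be a smooth projective connected curve of genus $g\geq1$ over $K$, with any reduction type. For a form $\eta$ of the second kind write $I_\eta$ for a Coleman primitive, so that the cup product is $\eta\cup\eta'=\sum_x\Res_x I_\eta\eta'$.

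Put $\Omega=H^0(X,\Omega^1)$ and fix an isotropic complement $W$ of $\Omega$ in $H^1_{dR}(X)$. Choose bases $\omega_i$ of $\Omega$ and $\eta_i$ of $W$ with $\eta_i\cup\omega_j=\delta_{ij}$. Let $a_i,b_i$ be the basis of $H=H^1_{dR}(X)^\vee$ dual to $\omega_i,\eta_i$. Thus the $a_i$ span the annihilator of $W$.

\subsection{The integral}

Let $U=X\setminus S$ with $S$ finite and non-empty. By Appendix \ref{app:pi}, the Lie algebra $\fg_U$ of the fundamental group acts on Coleman functions on $U$ by $\calo(U)$-linear derivations commuting with $d$. It is generated by $H$ and by elements $c_x$, $x\in S$, with the single relation
\begin{equation}\label{eq:rel}
\sum_i[a_i,b_i]=\sum_{x\in S}c_x .
\end{equation}
For $h\in H$ we have $hI_\eta=\pair{h,\eta}$. Near $x$ a Coleman function has an expansion in $K((z))[\log z]$, on which $c_x$ acts as $\partial/\partial\log z$.

\begin{TL}\label{lem:solve}
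Given Coleman functions $f_i',f_i,f_x$ on $U$, the system
$$a_i\Phi=f'_i,\qquad b_i\Phi=f_i,\qquad c_x\Phi=f_x$$
has a solution if and only if $\sum_i(a_if_i-b_if_i')=\sum_xf_x$. The solution is unique up to $\calo(U)$. The same holds for Coleman $1$-forms.
\end{TL}
\begin{proof}
By (\ref{eq:rel}) the condition says that the data define a $1$-cocycle on $\fg_U$. The module of Coleman functions is $\calo(U)\otimes\calo(\pi_U)$ (Appendix \ref{app:pi}). Its $H^1$ vanishes and its $H^0$ is $\calo(U)$.
\end{proof}

\begin{D}\label{def:int}
A Coleman function $u$ on $U$ is \emph{integrable} if $a_iu=0$ for all $i$. Let $u$ be integrable and let $\alpha=\sum\eta_i\otimes\alpha_i\in W\otimes\Omega$. By Lemma \ref{lem:solve} there is a Coleman $1$-form $\zeta$ with
$$a_i\zeta=0,\qquad b_i\zeta=u\alpha_i,\qquad c_x\zeta=0 .$$
The last equation says that $\zeta$ is meromorphic at $x$. We put
$$\int_Xu\,\alpha=\sum_{x\in S}\Res_x\zeta .$$
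\end{D}

The residue theorem shows that this does not depend on $\zeta$. The first two equations say $h\zeta=u\pair{h,\alpha}$ for $h\in H$, so the bases play no role. Shrinking $U$ changes nothing. For $u=1$ we may take $\zeta=\sum I_{\eta_i}\alpha_i$, so $\int_X\alpha=\sum\eta_i\cup\alpha_i$. In particular
$$\mu=\frac1g\sum\eta_i\otimes\omega_i$$
has integral one. If $f:X'\to X$ is finite and $f^*W\subset W'$, then $f^*\zeta$ solves the system for $f^*u$ and $f^*\alpha$, by Theorem \ref{thm:grading}. Hence
\begin{equation}\label{eq:funct}
\int_{X'}f^*u\,f^*\alpha=\deg f\int_Xu\,\alpha .
\end{equation}

\subsection{Potentials and Green's identity}

\begin{D}
A \emph{potential} is an integrable function $u$ such that the forms $\alpha_i=d(b_iu)$ lie in $\Omega$, and such that $u\in n_x\log z+K[[z]]$ at each $x\in S$, with $n_x\in K$. Its \emph{divisor} is $\sum n_xx$, its \emph{curvature} is $\alpha=\sum\eta_i\otimes\alpha_i$, and its \emph{source} is
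$$\nu=\sum n_xx-\alpha\ \in\ \mathcal D:=(\op{Div}(X)\otimes K)\oplus(W\otimes\Omega).$$
\end{D}

An element of $\mathcal D$ can be evaluated on a potential: a point gives the value, and a form gives the integral. At a singular point $x$ we take the constant term of the expansion. This depends on a tangent vector $\xi$ at $x$, and is computed with a parameter $z$ such that $dz(\xi)=1$. The \emph{mass} of an element of $\mathcal D$ is its value on $1$. Applying (\ref{eq:rel}) to $u$ gives $\sum_ia_ib_iu=\int_X\alpha=\sum n_x$, so a source has mass zero.

\begin{TL}\label{lem:pot}
Every $\nu\in\mathcal D$ of mass zero is the source of a potential $u_\nu$, unique up to a constant.
\end{TL}
\begin{proof}
Write $\nu=\sum n_xx-\sum\eta_i\otimes\alpha_i$. As the mass is zero, we can solve $a_iu=0$, $b_iu=I_{\alpha_i}$, $c_xu=n_x$. Then $u-n_x\log z$ is meromorphic at $x$. By Riemann--Roch there is a form $\eta$ of the second kind on $U$ such that $I_\eta$ has the same polar parts. After adding an element of $\Omega$ we may assume that its class is in $W$. Then $u-I_\eta$ is a potential with source $\nu$.

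If $u$ has source zero, then $du$ is killed by $\fg_U$, so it is algebraic. It has no poles, so it lies in $\Omega$. Finally $\pair{a_i,du}=a_iu=0$ for all $i$, whence $du=0$.
\end{proof}

\begin{Prop}[Green's identity]\label{prop:greenid}
If $\nu,\nu'$ have mass zero, then $\nu'(u_\nu)=\nu(u_{\nu'})$.
\end{Prop}
\begin{proof}
Let $u,u'$ be the two potentials and $\alpha,\alpha'$ their curvatures. Since $\sum_ia_i(u'b_iu)=u'\sum n_x$, there is a $\Phi$ with
$$a_i\Phi=0,\qquad b_i\Phi=u'\,b_iu,\qquad c_x\Phi=n_xu' .$$
The form $\zeta=u\,du'-d\Phi$ is killed by the $a_i$ and the $c_x$, and $b_i\zeta=u\alpha_i'-u'\alpha_i$. Hence $\int u\alpha'-\int u'\alpha=\sum\Res_x\zeta$.

Near $x$ write $u=n\log z+f$ and $u'=n'\log z+f'$. Then $\Phi=\frac12nn'\log^2z+nf'\log z+m$ with $m$ meromorphic, and
$$\zeta=(n'f-nf')\frac{dz}z+f\,df'-dm .$$
The residue is $n'f(x)-nf'(x)$. Summing over $x$ gives the assertion.
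\end{proof}

\begin{D}
For $\nu,\nu'$ of mass zero put $G(\nu,\nu')=\nu'(u_\nu)$. Extend $G$ to a symmetric bilinear form on $\mathcal D$ by requiring $G(\mu,\cdot)=0$. The \emph{$p$-adic Kawazumi--Zhang invariant} of $(X,W)$ is
$$\varphi(X)=2\sum_{j,k}G(\eta_j\otimes\omega_k,\ \eta_k\otimes\omega_j).$$
\end{D}

This does not depend on the bases. For points $P\neq Q$ the number $G(P,Q)$ involves no tangent vector. The function $G(P,\cdot)$ is the potential with source $P-\mu$ and $\int_XG(P,\cdot)\mu=0$. We write $G_\xi(x,x)$ for the regularized diagonal value, so that $G_{\lambda\xi}(x,x)=G_\xi(x,x)+\log\lambda$.

\subsection{The main result on normalization}

A \emph{log function} on a line bundle is a Coleman function on the complement of the zero section with $\log(\lambda s)=\log\lambda+\log s$. Given a Green function $G'$, a log function on a line bundle over $X$ is \emph{admissible} if $\log s-G'(\dv s,\cdot)$ is constant for rational sections $s$.

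Besser's Green functions (\cite{B05}, Definition 5.1 and Theorem 5.10) are the functions $G'=\log(1)$ attached to the log functions on $\calo(\Delta)$ over $X\times X$ with the following properties.
\begin{enumerate}
\item $G'$ is symmetric.
\item The curvature is a prescribed element $\Theta$ of $(W\oplus W)\otimes H^0(X^2,\Omega^1)$, which restricts to $\mu$ on each $\{P\}\times X$. In our terms, $h\,d\log=\pair{h,\Theta}$ for $h\in H\oplus H$.
\item The induced log function on $\omega_X=\calo(-\Delta)|_\Delta$ is admissible.
\end{enumerate}
They exist and are unique up to a constant.

\begin{T}\label{thm:green}
The function $G(P,Q)$ is one of Besser's Green functions. It is the only one with $\int_XG(P,\cdot)\mu=0$ for all $P$. If $X$, $W$ and the logarithm are defined over a finite extension of $\Q_p$, then so are $G$ and $\varphi(X)$.
\end{T}
\begin{proof}
Let $G'$ be one of Besser's functions and let $Y$ be the complement of the zero section in $\calo(\Delta)$. The degree one part of $\fg_Y$ is $H\oplus H$. By property 2 the elements $(a_i,0)$ and $(0,a_i)$ send the log function to constants. By property 1 they send it to the same constant $k_i$.

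Restricting along the section $1$ over $\{P\}\times X$ gives $a_iG'(P,\cdot)=k_i$. If $s$ is a rational differential, restricting along the section $s^{-1}$ over the diagonal gives $a_i\log s=-2k_i$. On the other hand property 3 gives $a_i\log s=(2g-2)k_i$. Hence $k_i=0$.

So $G'(P,\cdot)$ is a potential with source $P-\mu$. By Lemma \ref{lem:pot}, $G'(P,Q)-G(P,Q)$ depends only on $P$. It is symmetric, hence constant. Uniqueness follows from $\int_X\mu=1$. The last statement holds because every step commutes with Galois conjugation.
\end{proof}

\begin{Cor}
If $X$ is an elliptic curve, then $G(0,nP)=\sum_{nT=0}G(T,P)$. This is the relation which normalizes N\'eron's function.
\end{Cor}
\begin{proof}
Both sides are potentials with the same source. Both have integral zero against $\mu$, by (\ref{eq:funct}).
\end{proof}

\section{The Noether formula}

\subsection{Intersection numbers}\label{sec:global}

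Let $F$ be a number field and $\chi=(\chi_v)$ a continuous $\Q_p$-valued id\`ele class character, ramified at every $v|p$. For $v|p$ write $\chi_v=t_v\circ\log_v$, where $\log_v$ is a branch of the logarithm on $F_v$ and $t_v:F_v\to\Q_p$ is linear and non-zero. For finite $v\nmid p$ let $\pi_v$ be a uniformizer.

Let $X/F$ be a curve of genus $g\geq2$ whose minimal regular model is semistable. Choose an isotropic complement $W_v$ for each $v|p$. An invertible $\calo_F[1/p]$-module $N$ with log functions above $p$ has the degree
$$\deg N=\sum_{v\nmid p}\op{ord}_v(s)\chi_v(\pi_v)+\sum_{v|p}t_v(\log s),$$
which does not depend on the rational section $s$.

For admissible log functions put $c(s)=\log s-G(\dv s,\cdot)$. The Deligne pairing $\pair{L,L'}$ of two admissible bundles has the log function
$$\log\pair{s,s'}=G(\dv s,\dv s')+\deg L\cdot c(s')+\deg L'\cdot c(s).$$
This is well defined, because $\log f-G(\dv f,\cdot)$ is constant for a rational function $f$. The degree of $\pair{L,L'}$ is the intersection number $L\cdot L'$. Theorem \ref{thm:green} gives the dualizing sheaf $\omega$ a canonical log function, and so $\omega\cdot\omega\in\Q_p$ is canonically defined.

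\subsection{The delta invariant}

Let $X$ be a curve over $K$ for the moment, and fix a log function on the line $\Lambda=\det\Omega$. Choose a theta characteristic $\kappa$ with $h^0(\kappa)=0$ and a point $Q$. Then $\kappa\simeq\calo(P_1+\dots+P_g-Q)$ for unique points $P_i\neq Q$.

Let $\vartheta^8_\kappa\in\Lambda^{\otimes4}$ be the eighth power of the algebraic theta constant. It is defined over $\Q$ on the moduli of pairs $(X,\kappa)$. Over $\mathbb C$ it equals, up to sign, $\theta[\kappa](0)^8$ times the fourth power of $2\pi i\,dz_1\wedge\dots\wedge2\pi i\,dz_g$ (\cite{MB2}). Put
$$R=\log\det\big(\omega_i(P_j)\big)+\sum_iG(P_i,Q)-\sum_{i<j}G(P_i,P_j),$$
where the determinant lies in $\bigotimes_j\omega_X|_{P_j}$. If some $P_i$ coincide, the singularities of the first and last terms cancel and we take the limit on $X^g$. Following Faltings \cite{Fa}, we define
$$\delta(X)=\log\vartheta_\kappa^8+8\log(\omega_1\wedge\dots\wedge\omega_g)-8R .$$
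The sign is opposite to his, since $\chi$ plays the role of $-\log|\cdot|$.

\begin{T}[Noether formula]\label{thm:noether}
The number $\delta(X)$ does not depend on $\kappa$, $Q$ or the basis. In the situation of Section \ref{sec:global}, let $\Lambda$ be the Hodge line of the model, with any log functions above $p$. Let $\delta_v$ be the number of geometric nodes of the fibre at $v$. Then
$$12\deg\Lambda=\omega\cdot\omega+\sum_{v\nmid p}\delta_v\chi_v(\pi_v)+\sum_{v|p}t_v\big(\delta(X_v)\big).$$
\end{T}
\begin{proof}
Put $D=\sum P_i-Q$. Bilinearity and adjunction give an isomorphism
$$\pair{D,\omega-D}\simeq\bigotimes_i\omega|_{P_i}^{\otimes2}\otimes\bigotimes_i\pair{P_i,Q}^{\otimes2}\otimes\bigotimes_{i<j}\pair{P_i,P_j}^{\otimes-2}$$
which preserves log functions. So $\det(\omega_i(P_j))^2$ defines an element of the left hand side with logarithm $2R$. An isomorphism $\calo(2D)\simeq\omega$ gives
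$$\pair{D,\omega-D}^{\otimes4}\simeq\pair{2D,2\omega-2D}\simeq\pair{\omega,\omega}.$$
Since $2D$ and $2\omega-2D$ have the same degree, this does not depend on the isomorphism chosen, and it preserves log functions. We obtain $m\in\pair{\omega,\omega}$ with $\log m=8R$. The construction of $m$ is algebraic over $\Q$, and over $\mathbb C$ the same formula gives its Arakelov norm.

Let $\mathrm M:\Lambda^{\otimes12}\to\pair{\omega,\omega}$ be Mumford's isomorphism and consider the ratio
$$r=m\big/\mathrm M\big(\vartheta_\kappa^8\otimes(\omega_1\wedge\dots\wedge\omega_g)^{\otimes8}\big).$$
It is an algebraic function of $(X,\kappa,Q)$, defined over $\Q$.

Over $\mathbb C$ take an orthonormal basis. Faltings' definition of his invariant $\delta_F$ reads $\|m\|=e^{\delta_F}\|\theta\|(\kappa)^8$. We have $\|\vartheta^8_\kappa\|=(2\pi)^{4g}\|\theta\|(\kappa)^8$, and $\mathrm M$ has norm $(2\pi)^{-4g}e^{\delta_F}$ by \cite{MB1}. Thus $|r|=1$ at every complex point. The space of triples $(X,\kappa,Q)$ with $h^0(\kappa)=0$ is geometrically connected. Hence $r$ is a rational constant, and $r=\pm1$.

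Returning to $K$, we conclude that $\log\mathrm M(s)=\log s-\delta(X)$ for all $s$. This proves the first assertion. For $v\nmid p$ one has $\op{ord}_v\mathrm M(s)=\op{ord}_vs-\delta_v$ (\cite{MB1}), and the formula follows by taking degrees.
\end{proof}

\begin{remark}
Adding $c$ to the log function on $\Lambda$ adds $12c$ to $\delta$. So there is a unique log function on $\Lambda$ with $\delta=0$, and its degree is a canonical $p$-adic Faltings height.
\end{remark}

\section{Heights of Gross--Schoen cycles}

\subsection{The main result on heights}

We keep the situation of Section \ref{sec:global} and assume that $X$ has good reduction above $p$. For $v\nmid p$ let $\Gamma_v$ be the geometric dual graph, with edges of length one. Let $g_{\Gamma_v}$ be its admissible Green function \cite{Z93} and $\varphi(\Gamma_v)$ Zhang's invariant (cf. Section \ref{sec:graph}). Put
$$\varphi_v=\varphi(\Gamma_v)\chi_v(\pi_v)\quad(v\nmid p),\qquad\varphi_v=t_v\big(\varphi(X_v)\big)\quad(v|p).$$
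Using Zhang's admissible metrics at the places $v\nmid p$, in place of the model, gives intersection numbers $(L\cdot L')_a$. On divisors of degree zero they are the Coleman--Gross heights (\cite{B05}, Theorem 7.3).

For a divisor $e$ of degree one let $\Delta_e$ be the modified diagonal cycle on $X^3$ (\cite{GS}, \cite{Z10}), and put $Z_e=(2g-2)e-K_X$. The Abel--Jacobi class of $\Delta_e$ lies in the summand $H^1(X)^{\otimes3}(2)$. We split the Hodge filtration of this summand by the tensors with at least two factors in $W_v$. Heights of cycles are those of Nekov\'a\v r (Appendix \ref{app:h}).

\begin{T}\label{thm:height}
For every $e$,
$$\pair{\Delta_e,\Delta_e}=\frac{2g+1}{2g-2}\,(\omega\cdot\omega)_a-\frac3{2g-2}\pair{Z_e,Z_e}-\sum_v\varphi_v .$$
\end{T}

The proof occupies the rest of this section. Under a finite extension of $F$ all terms are multiplied by the degree. We may therefore assume that the reduction is split and that there is a point $x\in X(F)$. Choose a non-zero tangent vector $\xi$ at $x$ which generates the tangent space of the model at each $v|p$. Let $o$ be the vertex of $\Gamma_v$ met by $x$, and put
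$$\gamma_v(\xi)=\chi_v(\pi_v)\big(\op{ord}_v\xi+g_{\Gamma_v}(o,o)\big)\quad(v\nmid p),\qquad\gamma_v(\xi)=t_v\big(G_\xi(x,x)\big)\quad(v|p).$$
Adjunction gives $(x\cdot x)_a=-(\omega\cdot x)_a=\sum_v\gamma_v(\xi)$, and hence
\begin{equation}\label{eq:hodge}
\pair{Z_x,Z_x}=(\omega\cdot\omega)_a+4g(g-1)\sum_v\gamma_v(\xi).
\end{equation}
Below, $\pm$ denotes a sign which depends only on conventions. The one sign that matters is determined at the end.

\subsection{A mixed extension}\label{sec:mixed}

Let $H$ be any symplectic space with basis $a_i,b_i$, where $a_i\cdot b_j=\delta_{ij}$. Let $\fL$ be the completed free Lie algebra on $H$, inside the tensor algebra, and put $\theta=\sum[a_i,b_i]$. Let $\fh_k$ be the space of derivations of degree $k$ which kill $\theta$.

We identify $\fh_1$ with the alternating tensors in $H^{\otimes3}$. Such a tensor $s=\sum s_1\otimes s_2\otimes s_3$ acts by $h\mapsto\sum(h\cdot s_1)s_2\otimes s_3$. The form on $H$ induces a form $s\cdot s'$ on $H^{\otimes3}$. Define
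$$C(h_1\otimes h_2\otimes h_3)=(h_1\cdot h_2)h_3,\qquad\ell(D)=\tr(CD|_H)\quad(D\in\fh_2).$$

\begin{TL}\label{lem:alg}
\begin{enumerate}
\item $\ell(\op{ad}\theta)=2g(2g+1)$.
\item For $s,s'\in\fh_1$ we have $\ell([s,s'])=-2q(s,s')$, where $q(s,s')=s\cdot s'+Cs\cdot Cs'$.
\item For $D\in\fh_2$, $\ell(D)$ is twice the sum over $i$ of the coefficient of $b_i$ in $CDb_i$.
\end{enumerate}
\end{TL}
\begin{proof}
The first point follows from $C(\theta\otimes h)=2gh$ and $C(h\otimes\theta)=-h$.

For the second, use a basis $e_i$ with $J_{ij}=e_i\cdot e_j$ and the summation convention. Then
$$Css'(e_m)=J_{mi}s'^{ijk}s^{nlr}\big(J_{jn}J_{lr}\,e_k+J_{kn}J_{jl}\,e_r\big).$$
The two terms have traces $Cs'\cdot Cs$ and $s'\cdot s$. Both are antisymmetric in $s,s'$, which gives the claim.

For the third, consider $T=\sum a_i\otimes Db_i-b_i\otimes Da_i$. The equation $D\theta=0$ says that $T$ is cyclically invariant. Lie elements of degree three are invariant under reversal, so $T$ is invariant under reversal of all four factors. The contraction of its two middle factors is therefore antisymmetric. This means $(CDh)\cdot h'=h\cdot(CDh')$. So the coefficient of $a_i$ in $CDa_i$ equals that of $b_i$ in $CDb_i$.
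\end{proof}

Now let $\fg$ be the Lie algebra of the $\Q_p$-unipotent \'etale fundamental group of $X_{\bar F}\setminus x$ at $\xi$. Let $\fg^n$ be its lower central series and $H=\fg/\fg^2$. One can identify $\fg$ with $\fL$ so that the loop around $x$ spans the line $\Q_p\theta=\Q_p(1)$.

Let $\fd$ be the space of derivations of $\fg/\fg^5$ which act on $H$ by a scalar and preserve this line, modulo those with image in $\fg^4$. It is a Galois representation. As a vector space,
$$\fd=\Q_pE\oplus\fh_1\oplus\fh_2,$$
where $E$ multiplies by $n$ in degree $n$. Let $M_\xi$ be the push-out of $\fd$ along $\frac12\ell:\fh_2\to\Q_p(1)$. Its graded pieces are $\Q_p$, $V=\fh_1=\wedge^3H(-1)$ and $\Q_p(1)$.

A Galois element acts on $\fL$ as $\exp(\tau_1+\tau_2+\cdots)\sigma_0$, with $\sigma_0$ graded and $\tau_k\in\fh_k$. It sends $E$ to $E-\tau_1-2\tau_2$, and $s\in\fh_1$ to $\sigma_0s+[\tau_1,\sigma_0s]$. The class $\tau\in H^1(F,V)$ of $\tau_1$ is the Johnson class. By Lemma \ref{lem:alg}, the two extension classes of $M_\xi$ are $\pm\tau$ and $\pm q(\tau,\cdot)$. Moreover $M_\xi$ is crystalline above $p$ by Theorem \ref{thm:olsson}. In the notation of Appendix \ref{app:h} we thus have
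\begin{equation}\label{eq:sum}
\sum_vh_v(M_\xi)=\pm h_q(\tau).
\end{equation}

Replacing $\xi$ by $\lambda\xi$ twists the Galois action by the Kummer cocycle of $\lambda$, with values in $\Q_p\op{ad}\theta$. By Lemma \ref{lem:alg} there is one sign $\epsilon$ such that, for all $v$,
\begin{equation}\label{eq:scale}
h_v(M_{\lambda\xi})-h_v(M_\xi)=\epsilon\,2g(2g+1)\chi_v(\lambda).
\end{equation}

\begin{Prop}\label{prop:local}
For every finite place $v$,
$$h_v(M_\xi)=\epsilon\big(\varphi_v+2g(2g+1)\gamma_v(\xi)\big).$$
\end{Prop}

\subsection{The places above $p$}

Let $v|p$. By Theorem \ref{thm:olsson} we may work with the de Rham Lie algebra $\fg_U=\fL$ of $U=X\setminus x$. It has the grading of Section \ref{sec:int} and the Hodge filtration at $\xi$. The Frobenius splitting of $M_\xi$ is given by the grading.

On the graded pieces, $\Fil^{-n}$ is spanned by the brackets with at most $n$ letters $a$. So $\Fil^0\fg_U$ is a complement to the ideal $\mathfrak a$ generated by the $a_i$. In particular there are unique elements
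$$\tilde b_i=b_i+\beta_i'+\beta_i''+\cdots\in\Fil^0\fg_U,$$
with $\beta_i',\beta_i'',\ldots\in\mathfrak a$ of degrees $2,3,\ldots$. Write the part of $\beta_i''$ with exactly one letter $a$ as
$$\sum_{k,l,m}n_{iklm}[b_k,[b_l,a_m]].$$
Put $\nu_{lm}=\eta_l\otimes\omega_m-\delta_{lm}x$. This has mass zero. Values at $x$ are taken with respect to $\xi$.

\begin{TL}\label{lem:n}
We have $n_{iklm}=-G(\nu_{lm},\nu_{ki})$.
\end{TL}
\begin{proof}
Fix $k,l,m$, and let $u$ be the potential with source $-\nu_{lm}$ and $u(x)=0$. Solve $a_j\Phi_0=0$, $b_j\Phi_0=\delta_{jk}u$, $c_x\Phi_0=0$. As in Lemma \ref{lem:pot}, choose $\eta$ with class in $W$ such that $\Phi=\Phi_0-I_\eta$ has no pole at $x$. Since $\Res_x\Phi\omega_i=0$, Definition \ref{def:int} gives
$$\eta\cup\omega_i=\Res_x\Phi_0\omega_i=\int_Xu\,\eta_k\otimes\omega_i=-G(\nu_{lm},\nu_{ki}).$$
Now $b_i\Phi=\delta_{ik}u-\eta\cup\omega_i$, so $(b_i\Phi)(x)=G(\nu_{lm},\nu_{ki})$.

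We have $a_j\Phi=a_ju=0$ and $b_ju=\delta_{jl}I_{\omega_m}+\text{const}$. So the only word containing a letter $a$ which does not kill $\Phi$ is $a_mb_lb_k$, and it sends $\Phi$ to $1$. Among the brackets above, this word occurs only in $[b_k,[b_l,a_m]]$, with coefficient one. Therefore
$$(\tilde b_i\Phi)(x)=G(\nu_{lm},\nu_{ki})+n_{iklm}.$$
Every word sends $\Phi$ to a combination of $\Phi,u,I_{\omega_m},1$, and none of these has a pole. So the left hand side vanishes by Lemma \ref{lem:fil}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local} for $v|p$]
Choose $f=E+f_1+f_2\in\Fil^0\fd$. After subtracting elements of $\Fil^0\fd$, we may assume that $f_1$ and $f_2$ strictly increase the number of letters $a$. For $f_1$ this says that it lies in the chosen complement of $\Fil^0V$. By Appendix \ref{app:h}, $h_v(M_\xi)=\pm t_v(\frac12\ell(f_2))$.

Modulo terms of degree at least four,
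$$f\tilde b_i-\tilde b_i=(\beta_i'+f_1b_i)+(2\beta_i''+f_1\beta_i'+f_2b_i)$$
lies in $\Fil^0\cap\,\mathfrak a=0$. The term $f_1\beta_i'$ has at least two letters $a$. So $f_2b_i$ and $-2\beta_i''$ have the same part with one letter $a$. We also have
$$C[b_k,[b_l,a_m]]=\delta_{km}b_l+2\delta_{lm}b_k .$$
Lemmas \ref{lem:alg} and \ref{lem:n} now give
$$\tfrac12\ell(f_2)=-2\sum_{i,k}(n_{ikik}+2n_{iikk})=2\sum_{i,k}G(\nu_{ik},\nu_{ki})+4\sum_{i,k}G(\nu_{kk},\nu_{ii}).$$
Since $\sum\eta_i\otimes\omega_i=g\mu$ and $G(\mu,\cdot)=0$, this equals
$$\varphi(X_v)+2g\,G_\xi(x,x)+4g^2G_\xi(x,x).$$
This is the proposition up to a sign independent of $\xi$. As $\chi_v$ is ramified, we can apply (\ref{eq:scale}) to a unit $\lambda$ with $\chi_v(\lambda)\neq0$. This shows that the sign is $\epsilon$.
\end{proof}

\subsection{The other places}\label{sec:other}

Let $v\nmid p$. We allow any regular semistable model, and suppose first that $\xi$ generates its tangent space at $x$. Let $\Gamma$ be the dual graph, $g_w$ the genus of a vertex $w$, and $y$ the length coordinate on edges. For a $1$-form $c$ on $\Gamma$ put
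$$\nabla c=c'(y)\,dy+\sum_w\Big(\sum_{e\text{ leaving }w}c_e(0)\Big)\delta_w .$$
A form is harmonic if $\nabla c=0$. Every form is uniquely the sum of a harmonic form and an exact form, and these are orthogonal.

Let $\psi_1,\dots,\psi_n$ be an orthonormal basis of harmonic forms, and put $k(y,y')=\sum\psi_i(y)\psi_i(y')$. Zhang's admissible measure is
$$\mu_\Gamma=\frac1g\Big(k(y,y)\,dy+\sum g_w\delta_w\Big).$$
Its Green function satisfies $-\nabla d\,g_\Gamma(\cdot,y')=\delta_{y'}-\mu_\Gamma$ and $\int g_\Gamma(\cdot,y')\mu_\Gamma=0$. We show in Section \ref{sec:graph} that
\begin{equation}\label{eq:phigraph}
\varphi(\Gamma)=2\iint g_\Gamma(y,y')k(y,y')^2\,dy\,dy'+2\sum_wg_w\,g_\Gamma(w,w).
\end{equation}

By Theorem \ref{thm:oda} the action of inertia is topological, and we may compute it with complex coefficients. Let $H$ be the orthogonal sum of the span of $a_i,b_i$ ($i\leq n$) and of the spaces $H_w$ of Theorem \ref{thm:oda}. Then $\theta=\sum[a_i,b_i]+\sum\theta_w$. Put
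$$A=\sum\psi_ia_i,\qquad B=\sum\psi_ib_i,\qquad\varpi=[A,B]\,dy+\sum\theta_w\delta_w .$$
The $\fL$-valued measure $\varpi$ has total mass $\theta$.

\begin{TL}\label{lem:mono}
There is an identification $\fg\simeq\fL$ for which the logarithm of the monodromy is $\pm(N_0+N_1+N_2+\cdots)$, with $N_k$ of degree $k$, such that $N_1=0$ and
$$\ell(N_2)=\varphi(\Gamma)+2g(2g+1)g_\Gamma(o,o).$$
\end{TL}
\begin{proof}
\emph{The identification.} There is an $\fL$-valued form $c=B+c_2+c_3+\cdots$, with $c_k$ exact and of degree $k$, such that
$$\nabla c=-[A,c]\,dy-\sum\theta_w\delta_w+\theta\delta_o .$$
Indeed, we can solve degree by degree, because the right hand side has total mass zero. In degree two this holds since $\int\varpi=\theta$. In higher degree it holds since $A$ is harmonic and $c_{k-1}$ is exact.

On an edge the equation says $c(y)=e^{-yA}c(0)e^{yA}$. At a vertex it says $\theta_w+\sum_ec_e(0)=0$, with $\theta$ in place of $0$ when $w=o$. These are the relations of Theorem \ref{thm:oda}. So we get a functor $\rho$ from the fundamental groupoid to $\exp\fL$. It is the identity on $H_w$, and sends $p_e$ to $e^A$, $l_e$ to $c_e(0)$ and $l_x$ to $-\theta$. It is surjective on first homology, hence an isomorphism between free Lie algebras of the same rank.

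\emph{The monodromy equations.} Let $T^\lambda$ fix the vertex groups and send $p_e$ to $\exp(\lambda l_e)p_e$. Let $\exp(\lambda N)$ be the induced automorphism of $\fL$. The functors $\exp(\lambda N)\rho$ and $\rho T^\lambda$ agree on loops at $\xi$. So they differ by conjugation with elements attached to the vertices.

Differentiating at $\lambda=0$ gives elements $u(w)\in\fL$ with $u(o)=0$. The derivation $N$ acts as $\op{ad}u(w)$ on the image of the vertex group at $w$. For an edge from $w$ to $w'$,
$$N(e^A)=(u(w)+c(0))e^A-e^Au(w').$$
Extend $u$ continuously to this edge by $N(e^{yA})=(u(w)+yc(0))e^{yA}-e^{yA}u(y)$. Differentiating this in $y$, and applying $N$ to $c(y)=e^{-yA}c(0)e^{yA}$, we obtain
$$NA=c+[u,A]-du,\qquad Nc=[u,c],\qquad Nh=[u(w),h]\quad(h\in H_w).$$

We separate degrees, and then harmonic and exact parts. In degree one we get $N_0A=B$ and $u_1=0$. In degree two we get $N_1=0$ and $du_2=c_2$. In degree three the harmonic parts give
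$$N_2a_i=\int\psi_i[u_2,A]\,dy,\qquad N_2b_i=\int\psi_i[u_2,B]\,dy,\qquad N_2h=[u_2(w),h].$$
Moreover $-\nabla du_2=\varpi-\theta\delta_o$ and $u_2(o)=0$. Hence $u_2(y)=\int j(y,y')\varpi(y')$, where
$$j(y,y')=g_\Gamma(y,y')-g_\Gamma(y,o)-g_\Gamma(o,y')+g_\Gamma(o,o).$$

\emph{The trace.} For $P\in\fL$ of degree two define $\hat P\in\op{End}H$ by $\hat Ph=-C(h\otimes P)$. Then $C[P,h]=(\tr\hat P)h+\hat Ph$. On an edge, $\hat\varpi$ sends $a_i$ to $\psi_iA\,dy$ and $b_i$ to $\psi_iB\,dy$. At $w$ it is the projection onto $H_w$. So $N_2h=\int[u_2,\hat\varpi h]$ for all $h\in H$, and
$$\ell(N_2)=\iint j(y,y')\Big(\tr\hat\varpi(y)\tr\hat\varpi(y')+\tr\big(\hat\varpi(y)\hat\varpi(y')\big)\Big).$$
We have $\tr\hat\varpi=2g\mu_\Gamma$, so the first term is $4g^2g_\Gamma(o,o)$. Also $\int\hat\varpi=1$, and
$$\tr\big(\hat\varpi(y)\hat\varpi(y')\big)=2k(y,y')^2\,dy\,dy'+2\sum g_w\,\delta_w(y)\delta_w(y').$$
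By (\ref{eq:phigraph}) the second term is $\varphi(\Gamma)+2g\,g_\Gamma(o,o)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local} for $v\nmid p$]
In $\fd$ we have $[N,E]=-2N_2$. By Appendix \ref{app:h}, $h_v(M_\xi)=\pm\ell(N_2)\chi_v(\pi_v)$. This is the proposition up to sign, when $\xi$ is a generator.

Now blow up the reduction of $x$. The generator becomes $\pi_v\xi$, the right hand side of (\ref{eq:phigraph}) is unchanged, and $g_\Gamma(o,o)$ increases by one. Comparing with (\ref{eq:scale}) shows that the sign is $\epsilon$. (If $\chi_v=0$ there is nothing to prove.) The case of general $\xi$ follows from (\ref{eq:scale}).
\end{proof}

\subsection{End of the proof, and a consequence}

\begin{proof}[Proof of Theorem \ref{thm:height}]
The cycle $\Delta_e$ is symmetric, so its class $\AJ(\Delta_e)$ lies in $H^1(F,V)$. Intersecting $\Delta_e$ with the diagonal of the first two factors and projecting to the third gives $Z_e$. Thus $C\AJ(\Delta_e)=\pm\AJ(Z_e)$.

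For $h\in H$ let $s(h)\in V$ be the sum of the three cyclic permutations of $\theta\otimes h$. Then $Cs(h)=(2g-2)h$ and $s(h)\cdot s'=3\,h\cdot Cs'$ for $s'\in V$. So $V=\ker C\oplus s(H)$ is an orthogonal decomposition, and it respects the Hodge splittings. Changing $e$ changes $\AJ(\Delta_e)$ only in $s(H)$.

The cup product on $X^3$ restricts to $-s\cdot s'$, by the Koszul sign rule. Hence
\begin{equation}\label{eq:h0}
\pair{\Delta_e,\Delta_e}=h_0-\frac3{2g-2}\pair{Z_e,Z_e}
\end{equation}
with $h_0$ independent of $e$. It remains to compute $h_0$.

We claim that $\tau=\pm\AJ(\Delta_x)$. If $g=2$ we take for $x$ a Weierstrass point. Both classes then vanish, since the hyperelliptic involution acts by $-1$ on $V$.

Let $g\geq3$, and let $X_x$ be the image of $X$ in its Jacobian $J$. Identify $H_3(J)=\wedge^3H$ with alternating tensors by summing over permutations with signs. Hain and Matsumoto \cite{HM} prove that $\AJ(X_x-[-1]_*X_x)=\pm2\tau$. The sum map $X^3\to J$ induces multiplication by $6$ on alternating tensors. It sends $\Delta_x$ to $[3]_*X_x-3[2]_*X_x+3X_x$. Since $[n]$ acts on $H_3(J)$ by $n^3$, this cycle has class $\pm(27-24+3)\tau=\pm6\tau$. The claim follows.

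By the definition of $q$ we now have $h_q(\tau)=-\pair{\Delta_x,\Delta_x}+\pair{Z_x,Z_x}$. Combine this with (\ref{eq:hodge}), (\ref{eq:sum}), (\ref{eq:h0}) and Proposition \ref{prop:local}. With $c=\frac{2g+1}{2g-2}$ we get
$$\pm\big(c\pair{Z_x,Z_x}-h_0\big)=c\pair{Z_x,Z_x}-c\,(\omega\cdot\omega)_a+\sum_v\varphi_v .$$
If the sign is positive, this is the theorem. If $g=2$, the left hand side is zero and the sign does not matter.

Suppose that $g\geq3$ and that the sign is negative. The sign does not depend on $F$, $x$ or the $W_v$. So $\pair{Z_x,Z_x}$ would be independent of $x$, over every finite extension of $F$ and for all choices of the $W_v$. At one place $v|p$, replace $\eta_i$ by $\eta_i+\sum m_{ij}\omega_j$ with $(m_{ij})$ symmetric. This changes the height by
$$\pm t_v\Big(\sum m_{ij}\int_{Z_x}\omega_i\int_{Z_x}\omega_j\Big)$$
(\cite{CG}). It would follow that the vector $(\int_{Z_x}\omega_i)_i$ is, up to sign, the same for all $x\in X(\bar F)$. This is absurd, since these points are dense in $X(K)$ and the vector has derivative $(2g-2)(\omega_i)_i$.
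\end{proof}

\begin{Cor}
If the Ceresa cycle of $X$ has torsion $p$-adic Abel--Jacobi class for some base divisor $e$, for example if $X$ is hyperelliptic, then
$$(\omega\cdot\omega)_a=\frac{2g-2}{2g+1}\sum_v\varphi_v .$$
\end{Cor}
\begin{proof}
The component of $\AJ(\Delta_e)$ in $\ker C$ does not depend on $e$. By the proof above it is proportional to the corresponding component of the Ceresa class, which is also independent of $e$. So $h_0=0$.
\end{proof}

\section{Comparison with Zhang's graph invariant}\label{sec:graph}

Let $L$ be the total length of $\Gamma$ and $K_\Gamma$ its canonical divisor. Zhang's invariant (\cite{Z10}, Theorem 1.3.1) is
$$\varphi(\Gamma)=-\frac L4+\frac14\int g_\Gamma(y,y)\big((10g+2)\mu_\Gamma-\delta_{K_\Gamma}\big).$$

\begin{Prop}
Formula (\ref{eq:phigraph}) holds.
\end{Prop}
\begin{proof}
Fix $y$ inside an edge. Put $f(y')=\partial_yg_\Gamma(y,y')$ and $m=\frac12\frac d{dy}g_\Gamma(y,y)$, and let a dot denote $\partial_{y'}$. The kernel of the harmonic projection is $k$, so $\dot f=-k$ away from $y$. The function $f$ is continuous away from $y$. At $y$ the one-sided limits are $f(y\pm)=m\pm\frac12$ and $\dot g_\Gamma(y,y\pm)=m\mp\frac12$.

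The harmonic form $k(y,\cdot)$ is orthogonal to $d(g_\Gamma f)$, which has an atom $g_\Gamma(y,y)$ at $y$. Therefore
$$\int g_\Gamma k^2\,dy'=g_\Gamma(y,y)k(y,y)+\int kf\dot g_\Gamma\,dy' .$$
Since $kf=-\frac12\partial_{y'}(f^2)$, integration by parts gives
$$2\int kf\dot g_\Gamma\,dy'=m^2-\tfrac14+\int f^2\mu_\Gamma .$$

Now integrate over $y$, and put $c=\int g_\Gamma(y,y)\mu_\Gamma$. We have $\int(\partial_yg_\Gamma)^2dy=g_\Gamma(y',y')$, so the last term contributes $c$. The right hand side of (\ref{eq:phigraph}) is therefore
$$(2g+1)c-\frac L4+\int m^2dy .$$
By admissibility (\cite{Z93}), $g_\Gamma(y,y)+g_\Gamma(K_\Gamma,y)$ is constant. Hence
$$\int m^2dy=\frac14\int g_\Gamma(y,y)\big((2g-2)\mu_\Gamma-\delta_{K_\Gamma}\big),$$
and the result follows.
\end{proof}

\appendix
\section{Unipotent fundamental groups}\label{app:pi}

We record the results on fundamental groups in the form in which they are used above. Let $Y$ be a smooth connected variety over $K$. Vologodsky \cite{Vo} constructs canonical paths in its unipotent de Rham fundamental groupoid, compatible with composition and with morphisms. They identify the fundamental groups at all base points with one group $\pi_Y$, whose Lie algebra we call $\fg_Y$.

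\begin{T}[\cite{Vo}, \cite{BL}, \cite{KL}]\label{thm:grading}
The weight filtration of $\fg_Y$ is split by a canonical Lie algebra grading $\fg_Y=\prod_{n\geq1}\fg_{Y,n}$, compatible with morphisms and with Galois conjugation. The space $\fg_{Y,1}$ is dual to the first cohomology of a smooth compactification.

If $Y$ is a curve, the same holds for tangential base points. At a puncture $x$, Coleman functions have expansions in $K((z))[\log z]$, and $\partial/\partial\log z$ is the action of an element $c_x\in\fg_{Y,2}$.
\end{T}

Let us indicate how this is read off from the references. The path spaces carry Frobenius and monodromy operators which satisfy the weight-monodromy property (\cite{Vo}, Theorem 26). On such objects the weight filtration has a canonical splitting, functorial and compatible with tensor products (\cite{BL}, \S2). The canonical path is the lift of $1$ given by this splitting, so conjugation by it is graded. For the expansions and for tangential base points see \cite{Vo}, \S3 and \cite{KL}. The local monodromy $c_x$ comes from a morphism $K(1)\to\fg_Y$, so it has degree two.

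A Coleman function is obtained by applying an $\calo_Y$-linear form to a section of a unipotent connection which is parallel along the canonical paths (\cite{B05}, \S2). The Lie algebra $\fg_Y$ acts on such sections, hence on Coleman functions. Equivalently, Coleman functions are the functions on the $\pi_Y$-torsor of paths over $Y$. For an affine curve $U$ this torsor is trivial, which gives the description $\calo(U)\otimes\calo(\pi_U)$.

The grading identifies $\fg_U$ with its associated graded, whose presentation is classical. The sign in (\ref{eq:rel}) is checked on a primitive of $I_{\eta_1}\omega_1$, on which both sides give $1$.

\begin{TL}\label{lem:fil}
Let $U=X\setminus x$, and let $\Phi$ be a Coleman function on $U$. Suppose that $\Phi$ and all its images under words in $\fg_U$ have expansions in $K[[z]][\log z]$. If $\tilde b\in\Fil^0\fg_U$, for the Hodge filtration at $\xi$, then $(\tilde b\Phi)(x)=0$.
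\end{TL}
\begin{proof}
Let $\mathcal P$ be the canonical extension to $X$ of the bundle of functions on the torsor of paths from $\xi$. Its fibre at $x$ is $\calo(\pi_U)$. It has a Hodge filtration by subbundles, which induces the tensor filtration on the graded pieces $H^1_{dR}(X)^{\otimes n}\otimes\calo_X$ (\cite{De}, \cite{Ha}). The hypothesis says that $\Phi$ is a global section of $\mathcal P$.

The quotient $\mathcal P/\Fil^1$ has graded pieces $\op{gr}_n=H^1(X,\calo)^{\otimes n}\otimes\calo_X$. For $n\geq1$ the connecting map $H^0(\op{gr}_n)\to H^1(\op{gr}_{n-1})$ is the identity up to sign, by the universal property of $\mathcal P$. So the global sections of this quotient are constant, and $\Phi\in K+\Fil^1$. The number $(\tilde b\Phi)(x)$ is the pairing of $\tilde b$ with the fibre of $\Phi$ at $x$. It vanishes because $\Fil^0\fg_U$ pairs to zero with constants and with $\Fil^1$.
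\end{proof}

\begin{T}[\cite{Ol}, including Chapter 9]\label{thm:olsson}
Let $v|p$, let $X$ have good reduction at $v$, and let $\xi$ have non-zero reduction. Then the nilpotent quotients of the \'etale Lie algebra of $X\setminus x$ at $\xi$ are crystalline. Fontaine's functor sends them to the corresponding de Rham Lie algebras, with their Frobenius and Hodge filtration.
\end{T}

In this case the grading is the one by Frobenius weights. The line of local monodromy is Frobenius-stable of weight $-2$, so it corresponds to the line spanned by $\theta$.

\begin{T}[\cite{Od}, \cite{BeD} \S3]\label{thm:oda}
Let $v\nmid p$ and use the notation of Section \ref{sec:other}. The unipotent fundamental groupoid of $X\setminus x$ is that of a topological surface glued from pieces indexed by the vertices of $\Gamma$. Inertia acts through the product of the Dehn twists along the gluing circles.

Explicitly, the Lie algebra of the piece $w$ is generated by a symplectic space $H_w$ of dimension $2g_w$, with element $\theta_w$, and by elements $l_e$ for the edges $e$ leaving $w$. For $w=o$ there is a further generator $l_x$, the loop at $\xi$. The relation is $\theta_w+\sum l_e=0$, where $l_x$ is included in the sum for $w=o$. The pieces are joined by paths $p_e$ with $p_e^{-1}l_ep_e=-l_{\bar e}$. The twist fixes the pieces and sends $p_e$ to $\exp(\pm l_e)p_e$, with the same sign for all $e$.
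\end{T}

The presentation of each piece is obtained by splitting the weight filtration of its mixed Hodge structure. The boundary loops are then conjugate to the $l_e$, and the conjugating elements are absorbed into the $p_e$.

\section{$p$-adic heights}\label{app:h}

We follow Nekov\'a\v r \cite{Ne}; see also \cite{BaD}. Let $V$ be a direct summand of $H^1(X)(1)$ or of $H^1(X)^{\otimes3}(2)$, with a complement to $\Fil^0$ at each $v|p$. There is a height pairing
$$H^1_f(F,V)\times H^1_f(F,V^*(1))\to\Q_p,$$
functorial for maps which respect the complements. For a pairing $q:V\times V\to\Q_p(1)$, let $h_q(\tau)$ be the height of $\tau$ against $q(\tau,\cdot)$. It is linear in $q$. The height of a cycle is obtained by taking for $q$ the cup product. We fix the overall sign so that on curves this is the Coleman--Gross height (\cite{B04}).

Let $M$ be a Galois representation with graded pieces $\Q_p,V,\Q_p(1)$, crystalline above $p$ and unramified almost everywhere. The height of its two extension classes is a finite sum $\sum_vh_v(M)$. We use three properties of the local terms.
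\begin{enumerate}
\item Adding the Kummer class of $\lambda$ to $M$ adds $\chi_v(\lambda)$ to $h_v(M)$, up to a sign independent of $v$.
\item Let $v\nmid p$ and let inertia act unipotently, with logarithm $N$. If $m\in M$ lifts $1$ and $Nm\in\Q_p(1)$, then $h_v(M)=\pm\chi_v(\pi_v)Nm$.
\item Let $v|p$, and split $D_{cris}(M)\otimes F_v$ by Frobenius weights. Let $f\in\Fil^0$ be the lift of $1$ whose middle component lies in the chosen complement. Then $h_v(M)$ is $\pm t_v$ of the last component of $f$.
\end{enumerate}

\end{document}
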